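\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bk}{{\bar k}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Plane-like minimal solutions]{Plane-like minimal solutions have no self-intersections in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

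\begin{abstract}
We consider minimal solutions of periodic elliptic variational problems on $\R^n$ that stay at bounded distance from a linear function $\alpha\cdot x$. In 1989, Bangert showed that such a solution does not cross its integer translates if $\alpha_1,\dots,\alpha_n,1$ are rationally independent, and asked what happens for other $\alpha$. We prove that the conclusion holds for every $\alpha$ when $n=2$. In higher dimensions, it holds whenever these numbers satisfy at most two independent rational relations. No symmetry or nondegeneracy is assumed. As a consequence, every minimizing phase transition in a planar periodic medium has its interface in a strip.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Settings}
We work in the framework of Moser \cite{Mo86}. Let $F=F(x,y,p)$ be locally of class $C^{2,\gamma}$ on $\R^n\times\R\times\R^n$ for some $\gamma\in(0,1)$, and suppose that
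\begin{equation}\label{con:F}
\begin{cases}
(x,y)\mapsto F(x,y,p) \text{ is $\Z^{n+1}$-periodic},\\
C^{-1}I\le F_{pp}\le CI,\qquad |F_{px}|+|F_{py}|\le C(1+|p|),\\
|F_{xx}|+|F_{xy}|+|F_{yy}|\le C(1+|p|^2).
\end{cases}
\end{equation}
The model is $F=\frac12|p|^2+W(x,y)$. For any function $G(x,y,p)$, we write $G[v]=G(x,v,Dv)$. A vector $\bk=(k,l)\in\Z^n\times\Z$ acts on functions by
\[
T_\bk v(x)=v(x+k)-l .
\]

\begin{defn}
A function $u\in H^1_{\rm loc}(\R^n)$ is a minimal solution if
\[
\int_{\R^n}\big(F[u+\varphi]-F[u]\big)\,dx\ge0
\]
for all compactly supported $\varphi\in H^1(\R^n)$. It has no self-intersections if, for each $\bk\in\Z^{n+1}$, one of the relations $T_\bk u<u$, $T_\bk u=u$, $T_\bk u>u$ holds on all of $\R^n$. A function $v$ is plane-like with rotation vector $\alpha$ if $v(x)-\alpha\cdot x$ is bounded.
\end{defn}

Moser proved that minimal solutions without self-intersections are plane-like, and Bangert \cite{Ba87,Ba89} classified them. For $n\ge2$, minimality alone does not exclude self-intersections, as the harmonic function $x_1x_2$ shows. Their absence is therefore imposed as a hypothesis in this theory (see also \cite{RS}). At the end of \cite{Ba89}, Bangert asked whether the growth condition can take its place. The question is discussed further in \cite{JV,FV}.

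\begin{quest}[Bangert]\label{q:B}
Is every plane-like minimal solution free of self-intersections?
\end{quest}

The answer involves the arithmetic of $\alpha$. Set
\[
\omega_\alpha(\bk)=\alpha\cdot k-l,\qquad \Lambda_\alpha=\{\bk\in\Z^{n+1}:\omega_\alpha(\bk)=0\},\qquad r(\alpha)=\operatorname{rank}\Lambda_\alpha .
\]
Then $0\le r(\alpha)\le n$, and $r(\alpha)=n$ exactly when $\alpha\in\Q^n$. The following is known.

\begin{itemize}
\item[(i)] The answer is yes for $n=1$, by Aubry--Mather theory (see \cite{Ba88}).
\item[(ii)] It is yes if $r(\alpha)=0$. This is due to Bangert \cite{Ba89}, and a detailed proof is in \cite{JV}.
\item[(iii)] There are positive results when $F$ has continuous symmetries. See \cite{MS} for $F$ independent of $y$, and \cite{FV} for $F$ independent of $x$ in low dimensions. For the Allen--Cahn energy, bounded minimal solutions are one-dimensional if $n\le7$ \cite{Sa}.
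\item[(iv)] The answer is no for $n\ge8$ and $\alpha=0$. Counterexamples are the Allen--Cahn minimizers of \cite{dPKW,LWW}, whose interfaces lie in no slab.
\end{itemize}

For a general integrand and $n\ge2$, we know of no earlier positive answer at any $\alpha$ with $r(\alpha)\ge1$.

\subsection{Main results}
We answer Question \ref{q:B} in the plane.

\begin{thm}\label{thm:plane}
Let $n=2$, and let $F$ satisfy \eqref{con:F}. A minimal solution has no self-intersections if and only if it is plane-like.
\end{thm}

Thus Bangert's classification describes all plane-like minimal solutions on $\R^2$. The ``only if'' part is Moser's theorem. The ``if'' part is a special case of the next result, in which the dimension is arbitrary.

\begin{thm}\label{thm:main}
Let $n\ge1$, and let $F$ satisfy \eqref{con:F}. Let $u$ be a plane-like minimal solution with rotation vector $\alpha$.
\begin{itemize}
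\item[(1)] $T_\bk u>u$ for every $\bk\in\Z^{n+1}$ with $\omega_\alpha(\bk)>0$.
\item[(2)] If $r(\alpha)\le2$, then $u$ has no self-intersections.
\end{itemize}
\end{thm}

For $n=3$, part (2) covers every $\alpha\notin\Q^3$. We do not settle the range $3\le r(\alpha)\le7$.

Our proof follows a scheme that Tran and Yu \cite{TY} used for the differentiability of effective fronts. They exchange pieces of minimizers that cross. They also show that two subsolutions agree to first order along the curves that both calibrate, so that only the gaps between these curves matter, and these gaps have finite total size. Here, graphs replace curves, and null Lagrangians replace subsolutions. Finiteness of the gaps is used twice. It first confines $u$ to a region that is effectively $r(\alpha)$-dimensional. It then allows us to treat infinitely many transition layers of $u$ at once.

Other ingredients also have a history. The finite volume of gaps is central in \cite{Ba87}. We build calibrations from Hilbert's invariant integral and Moser's regularization by an extra variable \cite{Mo89}; see \cite{Bes,CGN} for other uses of duality in this subject. The proof of part (1) shows that a crossing forces exponential growth, in the spirit of the one-dimensional dichotomy of \cite{MR}. Lemma \ref{lem:blow} uses the Modica--Mortola estimate (see \cite{Mod}).

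\subsection{Connection with phase transitions}
Let $A\in C^{2,\gamma}(\T^2)$ be a field of symmetric positive definite matrices. Let $W\ge0$ be locally $C^{2,\gamma}$ on $\T^2\times\R$ and vanish exactly at $y=\pm1$. Consider the energy
\begin{equation}\label{AC}
\int\Big(\frac12A(x)Du\cdot Du+W(x,u)\Big)\,dx .
\end{equation}
For energies of this type, minimizers with interface in a strip were constructed in \cite{Va}, following the work \cite{CL} on minimal surfaces. In the plane there are no others.

\begin{cor}\label{cor:AC}
Let $u:\R^2\to(-1,1)$ be a minimal solution for \eqref{AC}. There is a unit vector $\nu$ such that $u(\cdot+k)\ge u$ for all $k\in\Z^2$ with $\nu\cdot k>0$, and $u(x)\to\pm1$ uniformly as $\nu\cdot x\to\pm\infty$.
\end{cor}

This is a counterpart, for minimizers in periodic media, of De Giorgi's conjecture in the plane \cite{GG}. The proof in \cite{GG} differentiates the equation along translations, which is not possible here.

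\subsection{Open problems}
Two questions remain beyond our method.

\begin{quest}
Does Theorem \ref{thm:main}(2) hold when $r(\alpha)=3$? What is the least rank for which it fails?
\end{quest}

\begin{quest}
For $n=2$, is every minimal solution with bounded gradient plane-like?
\end{quest}

\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains the exchange estimate and the construction of calibrations. Theorem \ref{thm:main} and Corollary \ref{cor:AC} are proved in Section \ref{sec:proof}. The main step is Lemma \ref{lem:half}, which says that each transition layer is straight at large scales.

\section{Preliminaries}\label{sec:prelim}

In this section $n$ is arbitrary. The mean of a function on $\R^n$ is the limit of its averages over $B_R$ as $R\to\infty$. We use the following results. Parts (a)--(c) are from \cite[Sections 2--5]{Mo86}, combined with Schauder estimates, and (d) is from \cite{Se}.

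\begin{thm}\label{thm:known}
Assume \eqref{con:F}.
\begin{itemize}
\item[(a)] Minimal solutions are $C^2$ solutions of the Euler--Lagrange equation. If $v$ is minimal and $\operatorname{osc}(v-\beta\cdot x)+|\beta|\le M$, then $Dv$ is bounded in $C^{1,\gamma'}(\R^n)$, with bound and exponent depending only on $F$ and $M$. Limits in $C^1_{\rm loc}$ of minimal solutions are minimal.
\item[(b)] Each $\beta\in\R^n$ is the rotation vector of a minimal solution $v$ without self-intersections. Every such $v$ satisfies $\operatorname{osc}(v-\beta\cdot x)\le C(1+|\beta|)$.
\item[(c)] For $\beta\in\Q^n$, there are minimal solutions fixed by $T_\bk$ for all $\bk\in\Lambda_\beta$. Any two of them are equal or strictly ordered.
\item[(d)] For $v$ as in (b), the mean of $F[v]$ exists and depends only on $\beta$. It is a convex function $\ol F(\beta)$.
\end{itemize}
\end{thm}

Two Lipschitz functions with the same rotation vector $\beta$ can be joined across $B_{R+1}\setminus B_R$ at cost $O(R^{n-1})$. Hence, for any such function $v$, the averages of $F[v]$ have lower limit at least $\ol F(\beta)$. They converge to $\ol F(\beta)$ if $v$ is minimal.

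Let $u,v$ be minimal solutions with the same rotation vector. Put
\[
\mathcal A(x)=\int_0^1\big(D^2_{(y,p)}F\big)[v+\tau(u-v)]\,d\tau,\qquad
\cB(w,\varphi)=\int \mathcal A\,(w,Dw)\cdot(\varphi,D\varphi)\,dx .
\]
Then $\cB(u-v,\cdot)=0$. This is a uniformly elliptic equation with bounded H\"older coefficients. By the Harnack inequality and the gradient estimate \cite[Chapter 8]{GT},
\begin{equation}\label{harnack}
u\ge v\quad\Longrightarrow\quad |D(u-v)|\le C(u-v).
\end{equation}
In particular, $u\ge v$ implies $u>v$ or $u\equiv v$.

The next lemma measures what is gained by exchanging $u$ and $v$ on $\{u>v\}$. We write $\|\cB(w,\cdot)\|_\Omega$ for the norm in the dual of $H^1_0(\Omega)$, where $H^1_0(\Omega)$ carries the full $H^1$ norm.

\begin{lem}\label{lem:swap}
Let $w=(u-v)_+$. For a bounded open set $\Omega$, let $\Omega_t=\{\dist(\cdot,\Omega)<t\}$. Then, with $C$ independent of $\Omega$,
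\[
\|\cB(w,\cdot)\|_\Omega^2\le C\int_{\Omega_3\setminus\Omega}w^2\,dx .
\]
\end{lem}

\begin{proof}
Testing the equation of $u-v$ with $\chi^2w$, where $\chi$ is a cutoff function, gives
\begin{equation}\label{cacc}
\int\chi^2|Dw|^2\le C\int(\chi^2+|D\chi|^2)w^2 .
\end{equation}
Let $0\le\eta\le1$ be $1$-Lipschitz, equal to $1$ on $\Omega_1$ and to $0$ outside $\Omega_2$. The second difference
\[
F[u-\eta w]+F[v+\eta w]-F[u]-F[v]
\]
vanishes a.e.\ outside $\Omega_2\setminus\Omega_1$ and is at most $C(w^2+|Dw|^2)$. By \eqref{cacc}, its integral $J$ is at most $C\int_{\Omega_3\setminus\Omega}w^2$.

For bounded $p$ and arbitrary $(s,\xi)\in\R\times\R^n$, expanding first in $\xi$ and then in $s$ yields
\[
F(x,y+s,p+\xi)\le F+F_ys+F_p\cdot\xi+C(s^2+|\xi|^2).
\]
On $\Omega$ we have $v+\eta w=\max\{u,v\}$, and the first variation at this function is $\cB(w,\cdot)$. Let $\varphi\in C_c^\infty(\Omega)$. Compare $u$ with $u-\eta w$ and $v$ with $v+\eta w+\varphi$, and add the two inequalities. We get
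\[
0\le J+\cB(w,\varphi)+C\|\varphi\|_{H^1}^2 .
\]
It remains to optimize over multiples of $\varphi$.
\end{proof}

Let $\psi:\R^{n+1}\to\R^n$ and $\rho:\R^{n+1}\to[0,\infty)$ be Lipschitz and $\Z^{n+1}$-periodic. A \emph{leaf} is a function $q\in C^1(\R^n)$ with $Dq=\psi(x,q)$. Two leaves satisfy
\begin{equation}\label{leaves}
|D(q-\tilde q)|\le C|q-\tilde q|,
\end{equation}
so they are equal or strictly ordered. Define $z(x,y)=F_p(x,y,\psi(x,y))$ and
\[
N(x,y,p)=F(x,y,\psi)+z\cdot(p-\psi)-\tfrac12\rho^2,\qquad e=F-N .
\]
We call $e$ the excess. By \eqref{con:F},
\begin{equation}\label{excess}
C^{-1}\big(|p-\psi|^2+\rho^2\big)\le e(x,y,p)\le C\big(|p-\psi|^2+\rho^2\big).
\end{equation}

\begin{defn}\label{def:cal}
The pair $(\psi,\rho)$ is a calibration with constant $M$ if the following hold.
\begin{itemize}
\item[(1)] The $W^{1,\infty}$ norms of $\psi$ and $\rho$ are at most $M$.
\item[(2)] Every point of $\R^{n+1}$ lies on the graph of a leaf $q$, and $|D(\rho(x,q(x)))|\le M\rho(x,q(x))$ a.e.
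\item[(3)] For all Lipschitz $v,w$, in the sense of distributions,
\begin{equation}\label{null}
N[v]-N[w]=\Div\int_{w(x)}^{v(x)}z(x,y)\,dy .
\end{equation}
\end{itemize}
\end{defn}

Calibrations with constant $M$ form a compact set under uniform convergence. Along a convergent sequence, the leaves through a given point converge locally uniformly.

Let $v$ be Lipschitz with rotation vector $\beta$. Apply \eqref{null} with $w=\beta\cdot x+c$ and average over $c\in[0,1]$. We find that $N[v]$ has mean
\[
\ol N(\beta)=\int_{\T^{n+1}}N(x,y,\beta)\,dx\,dy .
\]
The function $\ol N$ is affine, and $\ol N\le\ol F$.

\begin{lem}\label{lem:cal}
For each $\beta\in\R^n$ there is a calibration, with constant locally bounded in $\beta$, such that $\ol N(\beta)=\ol F(\beta)$, and $T_\bk q\ge q$ for all leaves $q$ whenever $\omega_\beta(\bk)\ge0$.
\end{lem}

\begin{proof}
Add a variable $t\in\R$. The integrand $F^*=F(x,y,p)+\frac12p_{n+1}^2$ satisfies \eqref{con:F} in dimension $n+1$.

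\medskip\noindent{\bf Step 1.} Let $\beta\in\Q^n$ and $\sigma\in\Q\cap(0,1]$. Take a solution $U(x,t)$ given by Theorem \ref{thm:known}(c) for $F^*$ and $(\beta,\sigma)$. The ordered family in (c) contains all translates of $U$ in $t$. Since $\sigma>0$, it follows that $U$ is increasing in $t$. Applying \eqref{harnack} to difference quotients gives $|D_{x,t}U_t|\le CU_t$, and hence $U_t>0$.

The $t$-translates of $U$ take every value at the origin, so they exhaust the ordered family. Thus $T_\bk U$ is one of them. Iterating $T_\bk$ identifies the shift:
\begin{equation}\label{shift}
U(x+k,t)-l=U\big(x,t+\omega_\beta(\bk)/\sigma\big).
\end{equation}

Define $\psi(x,U)=D_xU$ and $\rho(x,U)=U_t$. These are $C^1$ functions, periodic by \eqref{shift}, and the leaves are the functions $U(\cdot,t)$. We have $\psi_y=D_xU_t/U_t$ and $\rho_y=U_{tt}/U_t$. Together with Theorem \ref{thm:known}(a),(b), this gives (1) and (2) of Definition \ref{def:cal}, uniformly in $\sigma$ and locally uniformly in $\beta$.

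Write $N=z\cdot p+h$, where $h=F(x,y,\psi)-z\cdot\psi-\frac12\rho^2$. The Euler--Lagrange equation of $U$ is
\[
\Div_xz+z_y\cdot\psi+\rho\rho_y=F_y(x,y,\psi).
\]
This says that $\Div_xz=h_y$, which gives \eqref{null}.

On each leaf, $N=F-\frac12U_t^2=2F-F^*$. Taking the mean in $x$ and then in $t$, we obtain
\begin{equation}\label{almost}
\ol N(\beta)\ge2\ol F(\beta)-\ol{F^*}(\beta,\sigma).
\end{equation}

\medskip\noindent{\bf Step 2.} Let $\beta\in\R^n$. Rational points are dense in the rational affine space $\{\beta':\Lambda_\beta\subset\Lambda_{\beta'}\}$. Choose such points $\beta_j\to\beta$, put $\sigma_j=1/j$, and take a limit of the calibrations from Step 1. The ordering of the leaves follows from \eqref{shift}.

The function $\ol{F^*}$ is continuous, and testing with functions independent of $t$ gives $\ol{F^*}(\beta,0)\le\ol F(\beta)$. So \eqref{almost} yields $\ol N(\beta)\ge\ol F(\beta)$.
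\end{proof}

\begin{lem}\label{lem:tilt}
For $\alpha,\nu\in\R^n$ there is a calibration $(\psi_\nu,\rho_\nu)$, with associated $z_\nu,N_\nu,e_\nu$, such that the following hold.
\begin{itemize}
\item[(1)] $\ol N_\nu(\alpha)=\ol F(\alpha)$, and $(\ol F-\ol N_\nu)(\alpha+\ep\nu)=o(\ep)$ as $\ep\downarrow0$.
\item[(2)] If $\bk\in\Lambda_\alpha$ and $\nu\cdot k\ge0$, then $T_\bk q\ge q$ for all leaves. Moreover, for Lipschitz $v$ and a.e.\ $x$,
\begin{equation}\label{gronwall}
\big(v-T_\bk v\big)_+^2(x)\le C_k\int_0^1e_\nu[v](x+\tau k)\,d\tau .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Take a limit of the calibrations of Lemma \ref{lem:cal} for $\beta=\alpha+\nu/j$. Their functions $\ol N$ support $\ol F$ at $\alpha+\nu/j$. By convexity, their slopes along $\nu$ converge to the right derivative of $\ep\mapsto\ol F(\alpha+\ep\nu)$ at $0$. This proves (1).

The ordering in (2) holds because $\omega_{\alpha+\nu/j}(\bk)=\nu\cdot k/j$. Let $q$ be the leaf with $q(x)=v(x)$. Then $(v-T_\bk v)(x)\le(q-v)(x+k)$. For a.e.\ $x$, Gr\"onwall's inequality on $[x,x+k]$ gives
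\[
|q-v|(x+k)\le C_k\int_0^1|Dv-\psi_\nu(\cdot,v)|(x+\tau k)\,d\tau .
\]
Now use \eqref{excess}.
\end{proof}

Finally, we need a structure theorem for planar sets \cite[Theorem 4 and Corollary 1]{ACMM}.

\begin{lem}\label{lem:jordan}
If $E\subset\R^2$ is bounded and has finite perimeter, then there are at most countably many rectifiable Jordan curves $\Gamma_i$, with interiors $D_i$, such that $\one_E=\sum_i\pm\one_{D_i}$ a.e.\ and $\operatorname{Per}(E)=\sum_i\cH^1(\Gamma_i)$.
\end{lem}

There is no cancellation in the corresponding sum for $D\one_E$. Hence each $\Gamma_i$ can be oriented so that, at $\cH^1$-a.e.\ point of it, $E$ has an approximate tangent half-plane lying to its left.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $u$ and $\alpha$ as in the theorem. We drop $\alpha$ from the notation $\omega_\alpha$, $\Lambda_\alpha$, $r(\alpha)$, and begin with part (1).

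\begin{lem}\label{lem:weak}
If $\omega(\bk)>0$, then $T_\bk u>u$.
\end{lem}

\begin{proof}
Let $v=T_\bk u$ and $w=(u-v)_+$. For a large integer $J$ and all $x$,
\[
\sum_{i=0}^{J-1}(v-u)(x+ik)=T_{J\bk}u(x)-u(x)\ge J\omega(\bk)/2 .
\]
Since $v-u$ is Lipschitz, there are $L>\sqrt n$ and $c>0$ such that every ball of radius $L$ contains a ball of radius $c$ on which $w=0$.

We claim that for each $\ep>0$ there is $C_\ep$ such that, for all $x$,
\begin{equation}\label{local}
\int_{B_L(x)}w^2\le\ep\int_{B_{2L}(x)}w^2+C_\ep\|\cB(w,\cdot)\|^2_{B_{2L}(x)} .
\end{equation}
Otherwise, \eqref{local} fails with $C_\ep=j$ at some point $x_j$. Normalize $w(x_j+\cdot)$ in $L^2(B_{2L})$. By \eqref{cacc}, a subsequence converges weakly in $H^1_{\rm loc}(B_{2L})$ and strongly in $L^2(B_L)$. We may assume that the translated coefficients converge uniformly. The limit is a nonnegative solution of an elliptic equation. It is nonzero, and it vanishes on a ball. This contradicts the Harnack inequality.

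Let $I(R)=\int_{B_R}w^2$ and $R'=R+3L+3$. Sum \eqref{local} over $x\in\Z^n\cap B_{R+L}$. The balls have bounded overlap, so testing with the sum of the local Riesz representatives gives
\[
\sum_x\|\cB(w,\cdot)\|^2_{B_{2L}(x)}\le C\|\cB(w,\cdot)\|^2_{B_{R+3L}} .
\]
For small $\ep$, Lemma \ref{lem:swap} now yields
\[
I(R)\le\tfrac12I(R')+C\big(I(R')-I(R)\big).
\]
Thus $I(R)\le\vartheta I(R')$ with a fixed $\vartheta<1$. Since $I(R)\le CR^n$, we get $w\equiv0$. Finally, $v\not\equiv u$, so \eqref{harnack} gives $v>u$.
\end{proof}

It remains to treat $\bk\in\Lambda$, and we may assume that $r\in\{1,2\}$. Let $V\subset\R^n$ be the $r$-dimensional span of $\{k:\bk\in\Lambda\}$. We let $\Lambda$ act on $\R^n$ through its first component, and write
\[
x=(x',x'')\in V\times V^\perp,\qquad \cC_R=\{x:|x'|<R\}.
\]
If $r=n$, the variable $x''$ is absent. For each $\nu\in V$, fix the calibration of Lemma \ref{lem:tilt}. Note that the leaves of $\psi_0$ are $\Lambda$-invariant.

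\begin{lem}\label{lem:gap}
There are $\Lambda$-invariant minimal solutions $q^-\le u\le q^+$, with rotation vector $\alpha$, that have the following properties.
\begin{itemize}
\item[(1)] $e_\nu[q^\pm]=0$ for all $\nu\in V$.
\item[(2)] Let $G=\{(x,y):q^-(x)<y<q^+(x)\}$. The map $G/\Lambda\to\T^{n+1}$ has bounded multiplicity.
\item[(3)] The function $m(x'')=\sup_{x'}(q^+-q^-)(x',x'')$ is bounded and integrable on $V^\perp$.
\end{itemize}
\end{lem}

\begin{proof}
\noindent{\bf Case 1.} $\alpha\in\Q^n$. Take for $q^\pm$ two vertical integer translates of a solution from Theorem \ref{thm:known}(c). The functions $e_\nu[q^\pm]$ are nonnegative and periodic with mean zero, so they vanish. The other assertions are clear.

\medskip\noindent{\bf Case 2.} $\alpha\notin\Q^n$. Then $\omega(\Z^{n+1})$ is dense in $\R$. Set
\[
q^+=\inf_{\omega(\bk)>0}T_\bk u,\qquad q^-=\sup_{\omega(\bk)<0}T_\bk u .
\]
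These functions are $\Lambda$-invariant. By Lemma \ref{lem:weak} and Theorem \ref{thm:known}(a), $T_\bk u\to q^\pm$ in $C^1_{\rm loc}$ as $\omega(\bk)\to0^\pm$. So they are minimal, with rotation vector $\alpha$.

Suppose that $e_\nu[q^+]$ is positive on a closed ball $B$. Then $\int_{B+k}e_\nu[u]\ge c>0$ whenever $0<\omega(\bk)<\ep$, for some $\ep>0$. These $k$ have positive density by Weyl's theorem. But $e_\nu[u]$ has mean $(\ol F-\ol N_\nu)(\alpha)=0$, a contradiction. The same argument applies to $q^-$, which proves (1).

If $\omega(\bk)>0$, choose $\bar h$ with $0<\omega(\bar h)<\omega(\bk)$. Then $q^+\le T_{\bar h}u\le T_\bk q^-$. So the map in (2) is injective, and
\[
\int_{\R^n/\Lambda}(q^+-q^-)\,dx\le1 .
\]
Together with \eqref{harnack}, this gives (3).
\end{proof}

\begin{lem}\label{lem:comp}
Let $\nu\in V$. Suppose that $v$ is Lipschitz, $q^-\le v\le q^+$, and $v=u$ outside some $\cC_R$. Then
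\begin{equation}\label{comp}
\int_{\{v\ne u\}}e_\nu[u]\le\int_{\{v\ne u\}}e_\nu[v].
\end{equation}
Moreover, for $R\ge1$,
\begin{equation}\label{growth}
\int_{\cC_R}e_\nu[u]\le CR^{r-1}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{harnack}, \eqref{excess} and $e_\nu[q^-]=0$, we have $e_\nu[u]\le Cm^2$. We may assume that the right side of \eqref{comp} is finite.

Let $v_M=u+\chi_M(x'')(v-u)$, where $\chi_M$ is a $1$-Lipschitz cutoff function equal to $1$ for $|x''|\le M$. By minimality and \eqref{null}, $\int(e_\nu[v_M]-e_\nu[u])\ge0$. Also $e_\nu[v_M]\le C(e_\nu[v]+m^2)$. Dominated convergence gives \eqref{comp}.

For \eqref{growth}, take $v=u+\eta(x')(q^--u)$, where $\eta$ is a $1$-Lipschitz cutoff function between $\cC_R$ and $\cC_{R+1}$. Then $e_\nu[v]$ vanishes on $\cC_R$ and is at most $Cm^2$ on $\cC_{R+1}\setminus\cC_R$.
\end{proof}

\begin{lem}\label{lem:crit}
The solution $u$ has no self-intersections provided that, for some $\nu\in V$,
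\begin{equation}\label{goal}
\liminf_{R\to\infty}\frac1R\int_{\cC_R}e_\nu[u]=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\bk\in\Lambda$. Changing its sign if needed, we assume that $\nu\cdot k\ge0$. Put $w=(u-T_\bk u)_+\le m$. By \eqref{gronwall} and \eqref{goal}, there are radii $R_i\to\infty$ with $\int_{\cC_{R_i+3}\setminus\cC_{R_i}}w^2\to0$.

Apply Lemma \ref{lem:swap} on $\cC_{R_i}\cap\{|x''|<M\}$. Let $M\to\infty$ and then $i\to\infty$. We get $\cB(w,\cdot)=0$. By the Harnack inequality, $w\equiv0$ or $w>0$. In view of \eqref{harnack}, $u$ and $T_\bk u$ are equal or strictly ordered.
\end{proof}

For $r=1$, \eqref{goal} follows from \eqref{growth}. From now on $r=2$, and we must improve \eqref{growth} from $O(R)$ to $o(R)$ by a suitable choice of $\nu$.

Label the leaves of $\psi_0$ between $q^-$ and $q^+$ as $q_s$, $0\le s\le S$, where
\[
s=\int_{\R^n/\Lambda}(q_s-q^-)\,dx .
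\]
By \eqref{leaves}, $0<q_{s'}-q_s\le C(s'-s)$ for $s<s'$. Let $K$ be the set of $s$ such that $\rho_0$ vanishes on the graph of $q_s$. It is closed and contains $0$ and $S$. For $s\notin K$, $\rho_0$ is positive on that graph. We call the components $g$ of $[0,S]\setminus K$ the \emph{gaps}. They satisfy
\begin{equation}\label{sum}
\sum_g|g|\le S<\infty .
\end{equation}
Our calibrations differ from one another only in the gaps.

\begin{lem}\label{lem:agree}
For $s\in K$ and $\nu\in V$, we have $e_\nu[q_s]=0$. Consequently, for all $s\in[0,S]$,
\begin{equation}\label{agree}
\big(|\psi_\nu-\psi_0|+\rho_\nu\big)(x,q_s(x))\le Cm(x'')\one_{\{s\notin K\}} .
\end{equation}
\end{lem}

\begin{proof}
We have $e_0[q_s]=e_0[q^-]=e_\nu[q^-]=0$. Thus \eqref{null} gives
\[
0\le e_\nu[q_s]=\Div\int_{q^-}^{q_s}(z_0-z_\nu)\,dy .
\]
The vector field on the right is $\Lambda$-periodic and bounded by $Cm$. Integrating over $\R^n/\Lambda$ with cutoff functions in $x''$, we find that $e_\nu[q_s]=0$. Estimate \eqref{agree} follows from \eqref{excess} and the Lipschitz bounds.
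\end{proof}

Let $\theta(x)$ be the value at the origin of the leaf of $\psi_0$ through $(x,u(x))$. By \eqref{leaves} and $\Lambda$-invariance, on each slab $\{|x''|\le M\}$,
\[
|D\theta|\le C_M|Du-\psi_0(x,u)| .
\]
For a gap $g$, let $I$ be a compact subinterval of the open interval $\{q_s(0):s\in g\}$. Let $f$ be a Lipschitz function that increases from $0$ to $1$ within $I$ and is constant on each side of $I$. By compactness, $\rho_0(x,u)\ge c>0$ at the points of the slab where $\theta\in I$. Hence, on the slab,
\begin{equation}\label{MM}
|Df(\theta)|+\one_{\{\theta\in I\}}\le C_{M,I,f}\,e_0[u]\,\one_{\{\theta\in I\}} .
\end{equation}

\begin{lem}\label{lem:blow}
There are $R_j\to\infty$ and sets $E_g\subset V$ of locally finite perimeter such that, for every gap $g$, every $s\in g$ and every $f$ as above,
\[
\one_{\{u>q_s\}}(R_jX,x'')\to\one_{E_g}(X),\qquad f(\theta(R_jX,x''))\to\one_{E_g}(X)
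\]
in $L^1_{\rm loc}(V\times V^\perp)$. If $g'$ lies above $g$, then $E_{g'}\subset E_g$.
\end{lem}

\begin{proof}
By \eqref{MM} and \eqref{growth}, the functions $f(\theta(RX,x''))$ are bounded in $BV_{\rm loc}$. Their derivatives in $x''$, and the indicators $\one_{\{\theta\in I\}}(RX,x'')$, are $O(1/R)$ in $L^1_{\rm loc}$. So a subsequence converges to the indicator of a set that does not depend on $x''$. Since $I$ can be enlarged, the limit is the same for all $f$ and all $s\in g$. A diagonal argument handles all gaps.
\end{proof}

We now compare $u$ with straight layers. Take $\nu\in V$, $c\in\R$ and $a\le b$ in $K$, with $a=b$ if $\nu=0$. For each $L\ge1$, there are Lipschitz functions $q_a\le\phi_j\le q_b$ and numbers $\ep_j\to0$ such that
\begin{equation}\label{straight}
\phi_j(x)=\begin{cases}q_a(x)&\text{if }\nu\cdot x\le(c-\ep_j)R_j,\\ q_b(x)&\text{if }\nu\cdot x\ge(c+\ep_j)R_j,\end{cases}
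\qquad\int_{\cC_{LR_j}}e_\nu[\phi_j]=o(R_j).
\end{equation}
We postpone their construction to Lemma \ref{lem:straight}. The corresponding limit sets are
\[
P_g=\begin{cases}V&\text{if }g\subset(0,a),\\ \{X:\nu\cdot X>c\}&\text{if }g\subset(a,b),\\ \emptyset&\text{if }g\subset(b,S).\end{cases}
\]

\begin{lem}\label{lem:cut}
Let $d:V\to\R$ be $1$-Lipschitz and let $\delta>0$, with $\{d\le\delta\}\subset B_L$. Put $O_j=\{x:d(x'/R_j)<0\}$. For every $\ell\ge1$,
\[
\limsup_{j\to\infty}\frac1{R_j}\int_{O_j\cap\{u>\phi_j\}}e_\nu[u]
\le\frac C\delta\int_{\{0\le d\le\delta\}}\Big(\frac1\ell+\ell\sum_g|g|\one_{E_g\setminus P_g}\Big)\,dX .
\]
Here $C$ is independent of $d,\delta,\ell,L$. The same holds with $\{u<\phi_j\}$ and $P_g\setminus E_g$.
\end{lem}

\begin{proof}
Write $R=R_j$ and $\phi=\phi_j$. Set $q_s=q^-$ for $s<0$ and $q_s=q^+$ for $s>S$. For $0\le\tau\le\delta R-\ell S$, define
\[
s_\tau(x)=\frac{R\,d(x'/R)-\tau}{\ell},\qquad \xi_\tau(x)=q_{s_\tau(x)}(x).
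\]
Then $\xi_\tau=q^-$ where $d(x'/R)\le0$, and $\xi_\tau=q^+$ where $d(x'/R)\ge\delta$. Use $v=\min\{u,\max\{\phi,\xi_\tau\}\}$ in \eqref{comp}. This gives
\begin{equation}\label{each}
\int_{O_j\cap\{u>\phi\}}e_\nu[u]\le\int_{\cC_{LR}}e_\nu[\phi]+\int_{\{\phi<\xi_\tau<u\}}e_\nu[\xi_\tau].
\end{equation}
On the last set, $0<s_\tau<S$ and $0<d(x'/R)<\delta$.

The map $(x,\tau)\mapsto(x,s_\tau(x))$ is bi-Lipschitz. So the chain rule applies for a.e.\ $(x,\tau)$ and gives $|D\xi_\tau-\psi_0(x,\xi_\tau)|\le\ell^{-1}\partial_sq_s$, where $s=s_\tau(x)$. Since $\partial_sq_s$ and $m$ are bounded, \eqref{excess} and \eqref{agree} yield
\[
e_\nu[\xi_\tau]\le C\ell^{-2}\partial_sq_s+Cm\one_{\{s\notin K\}} .
\]
Changing variables from $\tau$ to $s$, we obtain, for a.e.\ $x$,
\[
\int e_\nu[\xi_\tau]\one_{\{\phi<\xi_\tau<u\}}\,d\tau\le Cm(x'')\Big(\frac1\ell+\ell\sum_g\int_g\one_{\{\phi<q_s<u\}}(x)\,ds\Big).
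\]
Average \eqref{each} in $\tau$, divide by $R$, and substitute $x'=RX$. The conclusion follows from Lemma \ref{lem:blow}, \eqref{straight} and dominated convergence, since $m\in L^1$ and \eqref{sum} holds. For the second assertion, reverse the order.
\end{proof}

\begin{lem}\label{lem:half}
Up to a null set, each $E_g$ is $\emptyset$, $V$, or a half-plane.
\end{lem}

\begin{proof}
Write $E=E_g$, and let $a\in K$ be the left endpoint of $g$. Fix $I$ and $f$ for this gap. Call a simple rectifiable oriented arc a \emph{boundary arc} if, at $\cH^1$-a.e.\ point of it, $E$ has an approximate tangent half-plane lying to its left.

\medskip\noindent{\bf Step 1.} We show that every boundary arc is a segment. Suppose that one is not. Then some point of it can be strictly separated from both endpoints by a line. We may take this line parallel to $k$ for some $\bk\in\Lambda\setminus\{0\}$.

Thus there are a half-plane $Q=\{\nu\cdot X<c\}$, with $|\nu|=1$ and $\nu\cdot k=0$, and a subarc $\Gamma$ that has its endpoints on $\partial Q$ and otherwise lies in $Q$. Since $\nu\cdot X$ is not constant on $\Gamma$,
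\begin{equation}\label{positive}
|k\cdot D\one_E|(\Gamma)>0 .
\end{equation}

The arc $\Gamma$ and its chord bound a Jordan domain $\Delta\subset Q$. We assume that $\Delta$ lies to the left of $\Gamma$. The other case is symmetric, with $V\setminus E$ in place of $E$ and the second assertion of Lemma \ref{lem:cut}.

Let $Z=E\cap\Delta$. The set $(E\cap Q)\setminus Z$ has density zero at the points of $\Delta$, at the interior points of the chord, and at $\cH^1$-a.e.\ point of $\Gamma$. Hence $Z$ and $E\cap Q$ have the same tangent half-plane at $\cH^1$-a.e.\ point of the reduced boundary $\partial^*Z$.

For $0<\delta<1$, put
\[
\zeta_\delta(X)=\frac{|Z\cap B_\delta(X)|}{|B_\delta|},\qquad A_\delta=\Big\{\frac18\le\zeta_\delta\le\frac14\Big\}.
\]
The function $\zeta_\delta$ is $\delta^{-1}$-Lipschitz. For $X\in A_\delta$, the relative isoperimetric inequality gives $\cH^1(\partial^*Z\cap B_\delta(X))\ge\delta/C$. By Fubini's theorem, every measurable $A\subset A_\delta$ satisfies
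\[
|A|\le\frac C\delta\int_{\partial^*Z}|A\cap B_\delta(Y)|\,d\cH^1(Y).
\]
For $Y\in\partial^*Z$, the functions $\zeta_\delta(Y+\delta\,\cdot)$ converge locally uniformly, and their limit is at least $\frac12$ on the tangent half-plane. So $|A_\delta\cap E\cap Q\cap B_\delta(Y)|=o(\delta^2)$ for $\cH^1$-a.e.\ $Y$. Therefore
\[
|A_\delta|\le C\delta,\qquad|A_\delta\cap E\cap Q|=o(\delta).
\]

Apply Lemma \ref{lem:cut} with these $\nu,c,a$, with $b=S$, with $d=\delta(\frac14-\zeta_\delta)$, and with $\delta/8$ in place of $\delta$. Since the sets $E_{g'}$ are nested, $\sum_{g'}|g'|\one_{E_{g'}\setminus P_{g'}}\le S\one_{E\cap Q}$ a.e. Let $\ell\to\infty$ slowly as $\delta\to0$. Then the right side in Lemma \ref{lem:cut} is a number $\kappa_\delta\to0$.

Let $\Omega_\delta=\{\zeta_\delta>\frac14\}\cap Q$, and take an open set $\Omega\Subset\Omega_\delta$. Put $\tilde u=\max\{u,q_a\}$, so that $e_\nu[\tilde u]=e_\nu[u]\one_{\{u>q_a\}}$ a.e. For large $j$, the $|k|$-neighborhood of $R_j\Omega\times V^\perp$ lies in $O_j\cap\{\phi_j=q_a\}$. Since $\nu\cdot k=0$, we can use \eqref{gronwall} for both $\bk$ and $-\bk$. This gives
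\begin{equation}\label{small}
\limsup_{j\to\infty}\frac1{R_j}\int_{R_j\Omega\times V^\perp}|T_\bk\tilde u-\tilde u|^2\le C\kappa_\delta .
\end{equation}

The function $f(\theta)$ is unchanged if $u$ is replaced by $\tilde u$. Since the leaves are $\Lambda$-invariant, it follows that, for $|x''|\le1$,
\[
|f(\theta(x+k))-f(\theta(x))|\le C|T_\bk\tilde u-\tilde u|(x).
\]
The left side vanishes unless $\theta$ takes a value in $I$ on $[x,x+k]$. In that case $\int_0^1e_0[u](x+\tau k)\,d\tau\ge1/C$, by the Lipschitz bound on $\theta$ and \eqref{MM} for a slightly larger interval. By \eqref{growth}, the set of such $x$ with $x'\in R_j\Omega$ and $|x''|\le1$ has measure at most $CR_j$.

Now use the Cauchy--Schwarz inequality, \eqref{small} and Lemma \ref{lem:blow}. We get
\[
|k\cdot D\one_E|(\Omega)\le C\liminf_{j\to\infty}\frac1{R_j}\int_{R_j\Omega\times\{|x''|\le1\}}|f(\theta(x+k))-f(\theta(x))|\le C\sqrt{\kappa_\delta},
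\]
with $C$ independent of $\Omega$ and $\delta$. Thus $|k\cdot D\one_E|(\Omega_\delta)\to0$.

On the other hand, $\zeta_\delta\to\frac12$ at $\cH^1$-a.e.\ point of $\Gamma$. So $\cH^1$-a.e.\ point of $\Gamma$ lies in $\Omega_\delta$ for small $\delta$. Fatou's lemma now contradicts \eqref{positive}.

\medskip\noindent{\bf Step 2.} Apply Lemma \ref{lem:jordan} to $E\cap B_L$. By Step 1, the resulting curves meet the open disk $B_L$ in chords. Only finitely many of these chords meet $B_{L/2}$.

Two chords cannot cross in $B_L$. Indeed, following the first one up to the crossing and then the second would give a boundary arc that is not a segment. Since $L$ is arbitrary, the support of $D\one_E$ is a locally finite union of disjoint, hence parallel, lines.

\medskip\noindent{\bf Step 3.} Suppose that there are at least two lines. Two adjacent ones bound a strip $\Sigma$. By symmetry, assume that $\Sigma\subset E$. Fix $\delta>0$ such that the $2\delta$-neighborhood of $\Sigma$ meets $E$ only in $\Sigma$.

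Let $\Sigma_t$ be a rectangular piece of $\Sigma$ of length $t\ge1$. Apply Lemma \ref{lem:cut} with $\nu=0$, $b=a$ and $d=\dist(\cdot,\Sigma_t)-\delta$. By \eqref{MM} and lower semicontinuity, the left side is at least $C^{-1}|D\one_E|(\{d<0\})\ge t/C$. The right side is at most $C(t/\ell+\ell)$. Taking $\ell=\sqrt t$ and $t$ large gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:weak} and \ref{lem:crit}, it remains to prove \eqref{goal} for $r=2$.

The sets $E_g$ are nested. So those that are half-planes have a common inner unit normal $\nu$. If there are none, let $\nu$ be any unit vector of $V$. Since $K$ is closed, there are $a\le b$ in $K$ such that $E_g=V$ for $g\subset(0,a)$, $E_g$ is a half-plane for $g\subset(a,b)$, and $E_g=\emptyset$ for $g\subset(b,S)$.

Take $c=0$. Then each symmetric difference $E_g\triangle P_g$ is a strip or a null set. Use both assertions of Lemma \ref{lem:cut} with $d=|X|-t$, $\delta=t$ and $L=3t$. Since $e_\nu[u]=e_\nu[\phi_j]$ a.e.\ on $\{u=\phi_j\}$, we obtain
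\[
\limsup_{j\to\infty}\frac1{tR_j}\int_{\cC_{tR_j}}e_\nu[u]\le\frac C\ell+C\ell\sum_g|g|\,\frac{|(E_g\triangle P_g)\cap B_{2t}|}{t^2}.
\]
Each quotient on the right is at most $4\pi$ and tends to $0$ as $t\to\infty$. By \eqref{sum}, the whole sum tends to $0$. Letting $t\to\infty$ and then $\ell\to\infty$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AC}]
Change $W$ for $|y|>1$ so that it becomes $4$-periodic in $y$ and remains nonnegative and $C^{2,\gamma}$. Truncation at $\pm1$ does not increase the energy, so $u$ is still minimal. Theorem \ref{thm:plane}, applied to $u/4$, shows that the functions $u(\cdot+k)$, $k\in\Z^2$, are totally ordered.

The set $\{k\in\Z^2:u(\cdot+k)>u\}$ is closed under addition and does not contain $0$. Hence its convex hull does not contain $0$, and it lies in $\{\nu\cdot k\ge0\}$ for some unit vector $\nu$. It follows that $u(\cdot+k)\ge u$ whenever $\nu\cdot k>0$.

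Consequently, as $\nu\cdot k\to+\infty$, the functions $u(\cdot+k)$ converge in $C^1_{\rm loc}$ to $u^+=\sup_ku(\cdot+k)$. This is a periodic minimal solution. Its mean energy is $\ol F(0)=0$, so $u^+\equiv1$. In the same way, $u(\cdot+k)\to-1$ as $\nu\cdot k\to-\infty$.
\end{proof}

It remains to construct the straight layers.

\begin{lem}\label{lem:straight}
There exist functions $\phi_j$ satisfying \eqref{straight}.
\end{lem}

\begin{proof}
If $a=b$, take $\phi_j=q_a$ and use Lemma \ref{lem:agree}. Otherwise $\nu\ne0$. Write $R=R_j$ and $\beta=\alpha+\lambda_j\nu/R$. By Lemma \ref{lem:tilt}(1), we can choose $\lambda_j\to\infty$ so slowly that $\beta\to\alpha$ and
\[
\mu_j:=(\ol F-\ol N_\nu)(\beta)=o(1/R).
\]

Let $v$ be a solution from Theorem \ref{thm:known}(b) with rotation vector $\beta$. Then $e_\nu[v]$ has mean $\mu_j$. For each $k\in\Z^n$, choose $l\in\Z$ so that $v_k=T_{(k,l)}v$ satisfies
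\begin{equation}\label{position}
\big|v_k(x)-\alpha\cdot x-\lambda_j(\nu\cdot x/R-c)\big|\le C\qquad\text{on }\R^n,
\end{equation}
with $C$ independent of $j$ and $k$.

Let $G_M$ be the part of $G$ above $\cC_{LR}\cap\{|x''|<M\}$. By Lemma \ref{lem:gap}(2), each $\Z^{n+1}$-orbit meets $G_M$ in at most $C(LR)^2$ points, uniformly in $M$. Therefore
\[
\sum_{|k|\le J}\int e_\nu[v_k]\,\one_{G_M}(x,v_k(x))\,dx\le C(LR)^2\int_{B_{J+LR+M}}e_\nu[v]\,dx .
\]
Divide by $J^n$ and let $J\to\infty$. The infimum over $k$ of the integrals on the left is then at most $C(LR)^2\mu_j$.

For each $M$, choose $k$ that attains this infimum up to $1/M$. Let $v_*$ be a $C^1_{\rm loc}$ limit of these functions as $M\to\infty$. It satisfies \eqref{position}. Since $G$ is open, Fatou's lemma gives
\[
\int_{\cC_{LR}\cap\{q^-<v_*<q^+\}}e_\nu[v_*]\le C(LR)^2\mu_j=o(R).
\]
Set $\phi_j=\min\{q_b,\max\{q_a,v_*\}\}$. By Lemma \ref{lem:agree} and \eqref{position}, it satisfies \eqref{straight} with $\ep_j=C/\lambda_j$.
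\end{proof}

\end{document}
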